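# The Bose glass in every dimension: disorder destroys condensation in the dilute interacting Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider continuum bosons in any dimension, with a fixed repulsive interaction and a fixed nonnegative random potential. Both may be arbitrarily weak. For Anderson-type potentials we prove that, at every sufficiently small positive density, the ground state has no Bose–Einstein condensation in the thermodynamic limit. The one-particle density matrix decays stretched-exponentially, no orbital is macroscopically occupied, and there is no generalized condensation at low momenta. The grand-canonical ground state has the density fluctuations of an insulator. For general finite-range disorder, including Poisson impurities, the same holds outside a very thin set of chemical potentials.

## 1. Introduction

### 1.1 Previous results

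A nonnegative random potential helps the *ideal* Bose gas to condense [1, 2]. Among hard Poisson obstacles the condensate occupies only the lowest one-particle state [3, 4]. Jaeck, Pulé and Zagrebnov [5] showed that the disorder-induced condensate is also visible in momentum space: the distribution of kinetic energies has an atom at zero. Their motivation was the *interacting* gas, whose Bogoliubov theory presupposes condensation at zero momentum.

Physicists predict that at low density the interacting gas is instead a *Bose glass*: an insulator with neither a condensate nor a Mott gap [6, 7, 8]. The best rigorous results known to me are the following.

- In mean-field or Gross–Pitaevskii scalings, where the interaction depends on the particle number, condensation can survive the disorder [9, 10, 11].
- For $d\ge2$, Boccato, Kerner, Pechmann and Spitzer [11] show that strong enough repulsion excludes condensation into sufficiently *localized* orbitals. This leaves open extended orbitals, such as plane waves.
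- For $d=1$, Seiringer and Warzel [12] prove decay of the density matrix and absence of condensation and superfluidity for the disordered Tonks–Girardeau gas. They use its mapping to free fermions.
- Without disorder, recent preprints [13] prove that the dilute three-dimensional gas does condense in the thermodynamic limit, including for bounded radial interactions of the kind used here. We do not use these results.

To my knowledge, the Bose glass had not been established for a fixed interaction at positive density in any dimension $d\ge2$.

### 1.2 Results

Let $d\ge1$, and let $|x|$ be the maximum norm. For bounded open $\Lambda\subset\mathbb R^d$, the operator $H_\Lambda$ acts on the $n$-particle sector of bosonic Fock space as
$$H_\Lambda=\sum_{i=1}^n\big(-\Delta_i+V(x_i)\big)+\sum_{i<j}w(x_i-x_j),$$
with Dirichlet boundary conditions. We use three assumptions.

**(A1)** $w\ge0$ is even, bounded and compactly supported, and $w\ge w_0>0$ near $0$.

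**(A2)** $V\ge0$ is a measurable, $\mathbb Z^d$-stationary random field with finite range of dependence, and is not almost surely zero a.e. Moreover $\mathbb P(\sup_{[0,1]^d}V>s)\le Ce^{-cs}$, and $\inf\operatorname{spec}(-\Delta+V)=0$ almost surely.

**(A3)** $V=V_0+\sum_{j\in\mathbb Z^d}\xi_j\,u(\cdot-j)$. Here $u\ge0$ has compact support and $\sum_ju(\cdot-j)=1$. The $\xi_j$ are i.i.d., independent of $V_0$, with a density of bounded variation.

Poisson potentials with a bounded, compactly supported, nonnegative profile satisfy (A2). The Anderson potential, with independent values uniform in $[0,\lambda]$ on unit cubes, satisfies (A2) and (A3) for every $\lambda>0$.

Write $N(f)=\sum_if(x_i)$, $N_S=N(1_S)$ and $N=N(1)$. Let $E_\Lambda(n)$ be the $n$-particle ground-state energy. Put
$$G_\Lambda(\mu)=\min_n\big(E_\Lambda(n)-\mu n\big),$$
and let $n_\Lambda(\mu)$ be the smallest minimizer. The one-particle density matrix of a state is defined by $\langle g,\gamma f\rangle=\langle a^*(f)a(g)\rangle$. Put $\gamma_{xy}=\|1_x\gamma1_y\|$, where $1_x$ is the indicator of the unit cube at $x\in\mathbb Z^d$.

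**Theorem 1 (no condensation).** Assume (A1)–(A3). There are $\rho_0,\zeta,C>0$ such that for every $\rho\in(0,\rho_0)$ the following holds almost surely. Let $\Lambda=(-R,R)^d$ with $R\to\infty$, and let $n/|\Lambda|\to\rho$. Take any normalized $n$-particle states of energy $E_\Lambda(n)+o(|\Lambda|)$, for instance the ground states. Then:

- (a) $\limsup|\Lambda|^{-1}\sum_x\gamma_{x,x+r}\le Ce^{-|r|^\zeta}$ for every $r\in\mathbb Z^d$;
- (b) $\|\gamma\|/n\to0$;
- (c) $\limsup|\Lambda|^{-1}\operatorname{tr}\big[\gamma\,1(-\Delta_\Lambda\le\delta)\big]\le C\delta^{d/2}$ for $0<\delta\le1$.

For $w=0$ the ground state has $\|\gamma\|=n$, and the left side of (c) equals $\rho$. Thus any repulsion removes the atom of [5] from the dilute ground state.

**Theorem 2 (insulating ground state).** Assume (A1)–(A3). There are $\mu_0,\zeta,C>0$ such that for $0\le\mu\le\mu_0$ and every cube $\Lambda$, the ground state with $n_\Lambda(\mu)$ particles satisfies:

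- (a) $\mathbb E\,\gamma_{xy}\le C\exp\big(-\min\{|x-y|,\operatorname{dist}(x,\Lambda^c)\}^\zeta\big)$;
- (b) if $R\ge1$, $\Lambda\supset[-2R,2R]^d$, and $\varphi$ is real, Lipschitz and supported in $[-R,R]^d$, then
$$\mathbb E\operatorname{Var}N(\varphi)\le CR^d\|\nabla\varphi\|_\infty^2.$$

Part (b) says that polarization fluctuations are at most extensive, which is the standard criterion for an insulator [14]. In a superfluid one expects $R^{d+1}$.

The pressure $p(\mu)=-\lim G_\Lambda(\mu)/|\Lambda|$ exists and is convex (Lemma 9). The energy density is its Legendre transform, so it is differentiable at all but countably many $\rho$. At those densities the insulator has no Mott gap.

**Theorem 3 (general disorder).** Assume only (A1) and (A2). There is a set $\mathcal M\subset(0,1]$, with $|[0,s]\setminus\mathcal M|\le\exp(-s^{-1/6})$ for small $s$, with the following property. For $\mu\in\mathcal M$, the conclusions of Theorem 2 hold at $\mu$, and those of Theorem 1 hold at every $\rho\in\partial p(\mu)$, with $C$ depending on $\mu$. These densities are positive and tend to $0$ with $\mu$.

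We do not treat hard cores or positive temperature, and we do not obtain the expected exponent $\zeta=1$.

### 1.3 Method

The particles sit in rare wells and tunnel between them. We compare two copies of the path integral and show that they decouple into small space-time clusters.

Several tools are classical: multiscale analysis [15] in its form for time-independent disorder [16], swapping of clusters between copies [17], and splitting of a kernel [18]. The new difficulty is particle conservation. A well holding one extra particle cannot relax locally, and the energy of that particle depends on the whole system. Step 2 of Section 5 overcomes this by moving the extra particle into a third, finite copy, where a Wegner-type estimate [19] applies.

## 2. Basic estimates

Fix a large integer $\ell$ and $\mu\in[0,1/\ell]$. In Sections 2–5, constants depend only on $d$, $w$ and the law of $V$, and all statements are for $\ell\ge\ell_0$. Put
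$$K=H_\Lambda-\mu N-G_\Lambda(\mu)\ge0,\qquad T=e^{-\ell K},\qquad\text{so that }\|T\|=1.$$

We identify $x\in\mathbb Z^d$ with the *cell* $\ell(x+[0,1)^d)$, and a set of cells with its union (with the interior of the union, when it is used as a domain). Let $B(x,r)=\{y\in\mathbb Z^d:|y-x|\le r\}$. Cells at distance $1$ are *adjacent*, and *components* refer to this adjacency.

### 2.1 Particle numbers

Tile $\mathbb R^d$ by congruent cubes $q$ so small that $w\ge w_0$ on $q-q$. Then
$$\sum_qN_q^2\le C(H_\Lambda+N).\tag{1}$$
In particular, the minimum defining $G_\Lambda$ is attained.

**Lemma 1.** Replace $V-\mu$ by any locally bounded potential $\ge-4$. If an $n$-particle state $\Phi$ minimizes the energy over the whole Fock space, then $\langle N_q\rangle_\Phi\le C$ for all $q$.

*Proof.* Let $\chi$ be a smooth cutoff, equal to $1$ on $q$ and supported in $q$ and its neighbours. Test the eigenvalue equation with $\chi(x_1)^2\Phi$. By minimality, the Hamiltonian of particles $2,\dots,n$ is bounded below by the energy of $\Phi$. Hence
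$$\Big\langle\sum_{i\ne j}\chi(x_i)^2w(x_i-x_j)\Big\rangle\le\big\langle N(4\chi^2+\|\nabla\chi\|^2)\big\rangle,$$
where $\|\cdot\|$ on vectors is Euclidean. So $m=\max_q\langle N_q\rangle$ satisfies $w_0(m^2-m)\le Cm$. ∎

In particular $n_\Lambda(\mu')\le C|\Lambda|$ for $\mu'\le2$ and cubes of side at least $1$.

**Lemma 2.** If $h:\mathbb R^d\to[0,1]$ is Lipschitz and $\|\nabla h(x)\|\le h(x)$ a.e., then $\|e^{N(h)}e^{-K}\|\le\exp(C\int h)$.

*Proof.* Apply Lemma 1 to a ground state of $K-2N(h)$. Since $K\ge0$ and $\sup_qh\le C\int_qh$, we get $K-2N(h)\ge-C\int h$. In each particle sector, $\psi_s=e^{sN(h)}e^{-sK}\psi$ then satisfies, for $0<s\le1$,
$$\tfrac{d}{ds}\|\psi_s\|^2=-2\big\langle\psi_s,\big(K-N(h+s^2\|\nabla h\|^2)\big)\psi_s\big\rangle\le2C\Big(\int h\Big)\|\psi_s\|^2.\qquad∎$$

### 2.2 Most cells are usually empty

Call a cell $x$ *dry* if the lowest Dirichlet eigenvalue of $-\Delta+V$ in $B(x,2)$ is at least $\ell^{-1/2}$. The next lemma is a standard Lifshitz bound; compare [5, Section 5].

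**Lemma 3.** A cell is dry with probability at least $1-\exp(-c\ell^{1/4})$.

*Proof.* For some $a,b>0$, the lowest Neumann eigenvalue of a unit cube is at least $a$ with probability at least $2b$. Consider a lattice cube of side $r$. By Hoeffding's inequality on independent sublattices, with probability $1-Ce^{-cr^d}$ such unit cubes fill a subset $S$ of relative volume at least $b$. The Poincaré inequality in the cube then gives
$$\int|f|^2\le Cr^2\int\|\nabla f\|^2+C\int_S|f|^2\le Cr^2\int\big(\|\nabla f\|^2+V|f|^2\big).$$
Cover $B(x,2)$ by disjoint cubes with $r=\lfloor c'\ell^{1/4}\rfloor$ and $c'$ small. ∎

Identify Fock space with $L^2$ of finite configurations $X\subset\Lambda$, with measure $dX=dx_1\cdots dx_n/n!$. By the Feynman–Kac formula, the kernel of $e^{-\ell(H_\Lambda-\mu N)}$ is a sum over bijections $X\to Y$ of integrals over Brownian bridges of duration $\ell$.

Let $t_O(X,Y)\ge0$ be the contribution of those families of bridges whose set of visited cells is exactly $O$. We call $O$ the *occupied set*. Since $\ell$ exceeds the range of $w$, for $X,Y\subset O$ we have
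$$t_O(X,Y)=\prod_{D\text{ component of }O}t_D(X\cap D,\,Y\cap D).\tag{2}$$
If $D\subset\Lambda$, then $t_D$ does not depend on $\Lambda$. Let $T_S$ be the operator with kernel $e^{\ell G_\Lambda}\sum_{O\supset S}t_O$.

**Lemma 4.** Fix $\theta>0$. For large $\ell$, every finite set $S$ of dry cells satisfies $\|T_S\|\le e^{-\theta|S|}$, in any domain.

*Proof.* Put $\lambda=\theta+1$. For a path $\beta$, let $\nu(\beta)$ count the cells it visits, and let $\nu_S(\beta)$ count those in $S$. Let $k(x,y)$ be the integral of
$$e^{\mu\ell-\int V(\beta)}\big(e^{\lambda\nu_S(\beta)}-1\big)$$
over bridges from $x$ to $y$. This kernel is symmetric.

Making $m$ successive displacements of size $\ell$ in time $\ell$ has probability at most $(Ce^{-c\ell})^m$. Hence $e^{2\lambda\nu}$ has bounded expectation. By Cauchy–Schwarz, with $\mathbf E_x$ the Brownian expectation,
$$\int k(x,y)\,dy\le C\sum_{z\in S}\mathbf E_x\big[e^{-\int V(\beta)};\ \beta\text{ visits }z\big]^{1/2}.$$
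If $x$ lies in $B(z,1)$, the path either leaves $B(z,2)$ or stays there. So the expectation is at most $Ce^{-c\ell}+C\ell^{d/2}e^{-\sqrt\ell}$. For other $x$ it is at most $C\exp(-c|x-\ell z|^2/\ell)$. Therefore
$$\int k(x,y)\,dy\le h(x):=e^{-c\sqrt\ell}\sum_{z\in S}e^{-\|x/\ell-z\|}.$$
Here $h\le\frac12$, $\|\nabla h\|\le h$, and $\int h=o(1)|S|$ as $\ell\to\infty$.

Next use
$$e^{\lambda|S|}1_{S\subset O}\le\prod_\beta\big(1+(e^{\lambda\nu_S(\beta)}-1)\big).$$
Expand the product, and drop all interactions involving the selected paths. For $\Phi\ge0$, write $\Phi_X=\Phi(X\cup\cdot)$, and let $\operatorname{per}$ denote the permanent. Then
$$e^{\lambda|S|}\langle\Phi,T_S\Phi\rangle\le\iint\operatorname{per}k(X,Y)\,\langle\Phi_X,T\Phi_Y\rangle\,dX\,dY\le\int\prod_{x\in X}h(x)\,\langle\Phi_X,T\Phi_X\rangle\,dX.$$
The second step uses that $T$ is positive definite and $k$ is symmetric.

By Lemma 2, $T\le e^{-2K}\le e^{C\int h}e^{-2N(h)}$. So the right side is at most
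$$e^{C\int h}\int\Phi(X)^2\prod_{x\in X}\big(h(x)+e^{-2h(x)}\big)\,dX\le e^{|S|}\|\Phi\|^2.$$
Since $T_S$ has a symmetric nonnegative kernel, the lemma follows. ∎

## 3. Histories, replicas and clusters

### 3.1 Splitting the kernel

Let $D$ be a finite set of cells. Its *rooms* are its components for adjacency through $(d-1)$-dimensional faces. Put $D^\circ=\{x:B(x,1)\subset D\}$, and let $s_D(X)$ list the numbers of points of $X$ in the rooms.

For connected $D$, let $b_D(s)$ be the infimum of $t_D(X,Y)$ over $X,Y\subset D^\circ$ with $s_D(X)=s_D(Y)=s$. Define
$$t^{\rm m}_D(X,Y)=\begin{cases}b_D(s)&\text{if }X,Y\subset D^\circ\text{ and }s_D(X)=s_D(Y)=s,\\0&\text{otherwise.}\end{cases}$$
Then $0\le t_D^{\rm m}\le t_D$.

A *history* on the steps $a\le t<b$ consists of configurations $X_a,\dots,X_b$ and, for each step, an occupied set $O_t\supset X_t\cup X_{t+1}$ with some of its components *marked*. Its weight is the product of:

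- $e^{\ell G_\Lambda}$ for each step;
- $t_D^{\rm m}$ for each marked component;
- $t_D-t_D^{\rm m}$ for each unmarked component.

The *skeleton* of a history records the occupied sets, the marks, and the number of particles in each cell at each time. Histories of weight zero are ignored.

### 3.2 Norms of events

Consider several *replicas*, with the same $V$ and $\mu$ but possibly different domains. Let $F\ge0$ be a bounded function of their skeletons. Integrate $F$ against the product of the weights, keeping the initial and final configurations fixed. This gives the kernel of an operator $U(F)$ on the tensor product of the Fock spaces. By (2), $U(1)$ is the tensor product of the operators $T^{b-a}$.

A *slab* is an interval of steps. A *window* consists of two consecutive slabs of equal length. We number its steps $-M,\dots,M-1$.

A window may carry an *insertion* $A$, which is any positivity-preserving contraction on the tensor product. Its two halves then have separate skeletons $\sigma,\sigma'$, and we put
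$$U(F)=\sum_{\sigma,\sigma'}F(\sigma,\sigma')\,U(1_\sigma)\,A\,U(1_{\sigma'}).$$
The case $A=1$ is the *ordinary* window.

Write $\|F\|=\|U(F)\|$, and identify events with their indicators. This quantity is monotone and subadditive in $F$, and $\|1\|\le1$. It is submultiplicative for conditions on disjoint time intervals. Adding an unconstrained replica does not change it.

A family of events $(\mathcal E_i)$ is *$\delta$-rare* if $\|\bigcap_{i\in J}\mathcal E_i\|\le\delta^{|J|}$ for every finite $J$. For $\delta\le1$:
$$\text{the termwise union of }r\text{ families, each }\delta\text{-rare, is }r\delta^{1/r}\text{-rare.}\tag{3}$$
Indeed, there are $r^{|J|}$ ways to assign a family to each $i\in J$, and in each of them some family is used at least $|J|/r$ times.

### 3.3 The graph of two replicas

A *block* at step $t$ is a component of the union of the two occupied sets. A block $D$ is *cut* if it is a marked component in both replicas, with the same list $s_D$.

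Each step has two layers, $t^-$ and $t^+$. They carry the configurations at times $t$ and $t+1$, respectively. The vertices of the graph are the pairs $(x,t^\pm)$ with $x$ in a block at step $t$. There are three kinds of edges:

- between vertices over adjacent cells in the same layer;
- between $(x,t^-)$ and $(x,t^+)$, unless the block of $x$ is cut;
- between $(x,(t-1)^+)$ and $(x,t^-)$, if either replica has a particle in $x$ at time $t$.

No edges cross an insertion $A\ne1$. The connected components of the graph are called *clusters*. The *shadow* of a cluster is the connected set of cells over which it lies. Distances between vertices always mean distances between their cells.

**Lemma 5.**

(a) The difference between the two replicas' particle numbers in a cluster is the same in every layer of a slab. Call it the *charge*. In particular, a cluster that misses some layer is neutral.

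(b) Let $\mathcal C$ be a union of clusters whose shadows lie in both domains. Exchanging the two replicas on $\mathcal C$ preserves the graph and the weighted measure on histories. At each time it acts on the configurations by exchanging the contents of certain cells, determined by the skeleton and $\mathcal C$.

*Proof.* (a) The two layers of an uncut block lie in the same cluster and carry the same particle numbers. Each layer of a cut block contributes zero to the difference. An edge of the third kind joins the two vertices that carry any given particle.

(b) Exchange the particles at all vertices of $\mathcal C$. This is consistent because of the edges of the third kind. Exchange also the occupied sets and marks in the uncut blocks of $\mathcal C$.

An uncut block is exchanged entirely or not at all, so the product of its weights is unchanged. In a cut block, all four configurations lie in $D^\circ$ and have the same list $s$. Its weight remains $b_D(s)^2$, whichever layers are exchanged. Finally, exchanging the contents of cells preserves $dX\,dX'$. ∎

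In a window, call a vertex *central* if it belongs to step $-1$ or step $0$. A *path* moves along edges. A *walk* may in addition *jump* from any vertex to any central vertex at distance at most $2$. Edges across time $0$ are special cases of jumps.

## 4. Scales and good sites

Put
$$\alpha=40(d+1),\quad L_0=\ell,\quad L_{k+1}=L_k^\alpha,\quad M_k=2^{\lfloor L_k^{1/4}\rfloor},\quad\varepsilon_k=e^{-\sqrt{L_k}}.$$
A *$k$-site* is a point of $L_k\mathbb Z^d$. The $k$-site of a cell $x$ is $[x]_k=L_k\lfloor x/L_k\rfloor$. A set of $k$-sites is *separated* if their mutual distances exceed $30L_k$. The *charge gap* of a domain is
$$g_\Lambda(\mu)=\min_{n\ne n_\Lambda(\mu)}\big(E_\Lambda(n)-\mu n\big)-G_\Lambda(\mu).$$

A $0$-site $z$ is *good* if all cells of $B(z,8L_0)$ are dry. A $(k+1)$-site $z$ is *good* if:

- **(G1)** at most $L_k$ of the $k$-sites in $B(z,8L_{k+1})$ are bad;
- **(G2)** $V\le L_k$ on $B(z,8L_{k+1})$;
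- **(G3)** the cube $B(z,9L_{k+1})$ has charge gap at least $M_k^{-1/2}$.

Call $\mu$ *nonresonant* if, for every $k\ge0$, (G3) fails with probability at most $M_k^{-1/4}$.

**Lemma 6.**

(a) The resonant $\mu\in[0,1/\ell]$ have Lebesgue measure at most $\exp(-\ell^{1/5})$. Under (A3) there are none.

(b) For nonresonant $\mu$, a $k$-site is bad with probability $\pi_k\le\exp(-L_k^{1/(5\alpha)})$.

*Proof.* (a) Let $0<g\le1$. The function $n_\Lambda$ is nondecreasing. If the same $n$ is a minimizer at $\mu-g$ and at $\mu+g$, then $g_\Lambda(\mu)\ge g$. Hence
$$\mathbb P\big(g_\Lambda(\mu)<g\big)\le\mathbb E\big[n_\Lambda(\mu+g)-n_\Lambda(\mu-g)\big].\tag{4}$$
The integral of the right side over $\mu\in[0,1]$ is at most $Cg|\Lambda|$. By Markov's inequality, the resonant set has measure at most
$$\sum_kC(\ell L_{k+1})^dM_k^{-1/4}\le\exp(-\ell^{1/5}).$$

Under (A3), lowering $\mu$ by $2g$ is the same as raising each of the $O(|\Lambda|)$ relevant $\xi_j$ by $2g$. This changes their joint law by at most $Cg|\Lambda|$ in total variation. So (4) is at most $Cg|\Lambda|^2$. For the cube in (G3) and $g=M_k^{-1/2}$, this is at most $M_k^{-1/4}$.

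(b) Lemma 3 gives the case $k=0$. Goodness of a $k$-site $y$ depends only on $V$ in $B(y,10L_k)$, so separated sites are independent. If (G1) fails, there are at least $L_k/31^d$ separated bad sites. By induction,
$$\pi_{k+1}\le\big((17L_{k+1})^d\pi_k\big)^{L_k/31^d}+C(\ell L_{k+1})^de^{-cL_k}+M_k^{-1/4}\le\exp(-L_k^{1/5}).\qquad∎$$

## 5. The multiscale estimate

For a $k$-site $z$ and two replicas, define two events.

- $\mathrm{Hor}_k(z)$, in a window of $2M_k$ steps: some walk over $B(z,4L_k)$ has endpoints at distance at least $L_k$.
- $\mathrm{Ver}_k(z)$, in a slab of $M_k$ steps: some path over $B(z,4L_k)$ joins the first step to the last step.

**Proposition 7.** Let $(z_i)$ be separated good $k$-sites. Take two replicas whose domains contain every $B(z_i,10L_k)$. Then $(\mathrm{Hor}_k(z_i))$ is $\varepsilon_k$-rare for every insertion, and $(\mathrm{Ver}_k(z_i))$ is $\varepsilon_k$-rare.

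The proposition is deterministic, and it is uniform in the potential and the domains outside these boxes. We prove it by induction on $k$.

**The case $k=0$.** Either event gives a self-avoiding walk with $\lfloor\ell/2\rfloor$ vertices over dry cells. Each of these cells is occupied, at the relevant step, in one of the replicas.

There are at most $C_d^\ell$ choices of the walk and of these replicas. Each choice prescribes occupation of at least $\ell/5$ distinct pairs (cell, step). Apply Lemma 4 to each step of each replica, for all $i\in J$ at once. The intersection has norm at most $(C_d^\ell e^{-\theta\ell/5})^{|J|}$, which suffices for $\theta=\theta(d)$ large.

**The induction.** Assume the proposition at level $k$. Write $L,M$ for $L_k,M_k$, and $L',M'$ for $L_{k+1},M_{k+1}$. Let $z_i$, $i\in J$, be separated good $(k+1)$-sites.

### Step 1. Horizontal crossings

Take a walk realizing $\mathrm{Hor}_{k+1}(z)$, with $z=z_i$. Consider the distance from its starting cell.

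By (G1), the interval $[3L,L'-3L]$ contains a subinterval of length $L'/(2L)+4$ such that all cells of $B(z,4L')$ at those distances have good $k$-sites. Choose a portion of the walk that crosses this shell and stays in it.

Divide the window into slabs $[jM,(j+1)M)$. Give each vertex of the chosen portion the *label* $(y,j)$, consisting of its $k$-site and its slab. A label has at most $5\cdot3^d$ possible successors, because jumps land in slab $-1$ or slab $0$.

Erase loops from the sequence of labels, and keep the first $m=\lfloor L'/(4L^2)\rfloor$ of them. They are distinct. There are at most $CL'^dM'C^m$ possible sequences.

*Claim.* For each label $(y,j)$, either $\mathrm{Ver}_k(y)$ occurs in a slab, or $\mathrm{Hor}_k(y)$ occurs in a window of two slabs, located within $3$ slabs of $j$.

Let $v$ be a vertex with this label. Follow the full walk backwards from $v$, to the first vertex $u$ (possibly $v$ itself) that is central or at distance at least $L$ from $v$. The piece from $u$ to $v$ contains no jump. There are three cases.

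1. The piece meets three slabs. Then it crosses one of the slabs $j-1,j,j+1$, which gives $\mathrm{Ver}_k(y)$.
2. The piece lies in two consecutive slabs and $|u-v|\ge L$. This gives $\mathrm{Hor}_k(y)$.
3. Otherwise $u$ is central and $|j|\le2$. Follow the walk forwards from $u$ until it has moved by $L$. This happens because the end of the walk is at distance at least $3L$ from $v$. If this piece stays in slabs $-1$ and $0$, it gives $\mathrm{Hor}_k(y)$ there, since that window has the same central vertices as the large one. If it leaves these slabs, the path from the last central vertex before the exit crosses one of them, which gives $\mathrm{Ver}_k(y)$.

All these pieces lie over $B(y,4L)$. This proves the claim.

Now fix the label sequences for all $i\in J$. Fix also the type and time offset of each event, at a further cost $C^{m|J|}$. Among the $m|J|$ labels, at least $cm|J|$ share the same type, offset, parity of $j$, and residue of $y/L$ modulo $31$.

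The time intervals of these events are equal or disjoint. Within each interval, their sites are separated and good. The insertion lies outside or at the boundary of each interval, or at the centre of a window. So the induction hypothesis and submultiplicativity give
$$\Big\|\bigcap_{i\in J}\mathrm{Hor}_{k+1}(z_i)\Big\|\le\big(CL'^dM'C^m\varepsilon_k^{cm}\big)^{|J|}\le\varepsilon_{k+1}^{|J|}.$$
The last step holds because $m\sqrt L\ge cL'L^{-3/2}\gg\sqrt{L'}$, while $\log M'\le L'^{1/4}$.

### Step 2. Charged clusters are rare

In Steps 2 and 3 we work in an ordinary window of $2M$ steps. We use the following fact for a good $(k+1)$-site $z$.

$(*)$ *If a walk starts over $B(z,6L')$ and reaches distance $3L^2$ from its start, then $\mathrm{Hor}_k(y)$ occurs at some good $k$-site $y\in B(z,8L')$.*

Indeed, the first vertices at distance at least $0,2L,4L,\dots,2L^2$ have $L+1$ distinct $k$-sites. One of these is good by (G1), and from there the walk moves a further distance $L$.

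Let $\mathrm{Ch}_i$ be the event that some cluster with shadow in $B_i=B(z_i,5L')$ has nonzero charge. We prove:
$$(\mathrm{Ch}_i)\text{ is }\exp(-L^{1/3})\text{-rare}.\tag{5}$$

Add a third replica, whose domain is the union of the cubes $\Lambda_i=B(z_i,9L')$. These cubes do not interact, and the particle number in each is conserved. Let $\mathcal W$ be the event that, for every $i\in J$, replica 3 has a particle number different from $n_{\Lambda_i}(\mu)$ in $\Lambda_i$. By (G3),
$$\|\mathcal W\|\le e^{-2\sqrt M\,|J|}.\tag{6}$$

Put $B_i^+=B(z_i,5L'+1)$. Let $\mathcal C_i$ be the union of the clusters of the pair $(1,3)$ whose shadows meet $B_i^+$. Let $\mathrm{Esc}_i$ be the event that $\mathcal C_i$ leaves $B(z_i,7L')$. By $(*)$ and the induction hypothesis for the pair $(1,3)$, the family $(\mathrm{Esc}_i)$ is $(17L')^d\varepsilon_k$-rare.

On $\mathcal E=\bigcap_{i\in J}(\mathrm{Ch}_i\setminus\mathrm{Esc}_i)$ define, for each $I\subset J$, a map $\Theta_I$ in two stages.

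1. For each $i\in I$, exchange replicas 1 and 2 on the first charged cluster with shadow in $B_i$, in some fixed ordering of vertex sets.
2. For each $i\in J$, exchange replicas 1 and 3 on $\mathcal C_i$, computed after the first stage.

The first stage does not change the $(1,3)$ graph outside the boxes $B_i$. The set $\mathcal C_i$ consists of all vertices over $B_i^+$, together with those joined to them by paths outside $B_i$. Hence the part of $\mathcal C_i$ outside $B_i$ is unchanged, and $\mathrm{Esc}_i$ still fails. By Lemma 5, each stage is a weight-preserving involution on the set where it is defined. So $\Theta_I$ is injective and weight-preserving.

After $\Theta_I$, the particle number of replica 3 in $\Lambda_i$ is a sum of two terms. One is the initial particle number of replica 1 in $B_i$, taken after the first stage. The other comes from outside $B_i$ and does not depend on $I$.

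The sum therefore takes one value for $i\in I$ and another for $i\notin I$. The two values differ by the charge of the chosen cluster, so at least one of them differs from $n_{\Lambda_i}(\mu)$. Thus *every history in $\mathcal E$ is mapped into $\mathcal W$ by some $\Theta_I$.*

On the initial and final configurations, $\Theta_I$ permutes the three replicas within each cell of $\bigcup_i\Lambda_i$. Partition $\mathcal E$ according to $I$ and to these two cellwise permutations. There are at most $(2\cdot36^{(19L')^d})^{|J|}$ classes.

For each class, the kernel of $U$ is bounded by that of $P\,U(\mathcal W)\,P'$, where $P,P'$ are the unitaries implementing the permutations. By (6),
$$\|\mathcal E\|\le\big(2\cdot36^{(19L')^d}e^{-2\sqrt M}\big)^{|J|}\le\varepsilon_k^{|J|},$$
since $\sqrt M$ exceeds any fixed power of $L$. The same argument applies to subsets of $J$. Now (3) gives (5).

### Step 3. Cutting neutral clusters

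Let $\mathrm{Cr}_i$ be the event that a path over $B(z_i,4L')$ joins the first and last steps of the window. Let $Z_i$ be the set of cells of $B_i$ within distance $4L^2$ of a bad $k$-site of $B(z_i,8L')$. By (G1), $|Z_i|\le CL^{2d+1}$.

Let $\mathrm{Irr}_i$ be the union of the following five events:

- $\mathrm{Hor}_k(y)$ for some good $k$-site $y\in B(z_i,8L')$;
- $\mathrm{Ver}_k(y)$ in the lower slab, for some such $y$;
- $\mathrm{Ch}_i$;
- replica 1 has more than $L^{3d+2}$ particles in $Z_i$ at time $0$;
- the same for replica 2.

Each of the five families is $\exp(-L^{1/3})$-rare. For the first three, this follows from the induction hypothesis and (5). For the last two, take $S=\bigcup_iZ_i$ and $h=e^{-\operatorname{dist}(\cdot,S)}$, with Euclidean distance, in Lemma 2. This gives
$$\|1(N_S\ge a)\,T\|\le e^{C\ell^d|S|-a}.$$
By (3), $(\mathrm{Irr}_i)$ is $\frac12$-rare.

Put $\eta=\exp(-L^{8d+8})$. Let $F\ge0$ be any function of the events $\mathrm{Cr}_j$ and $\mathrm{Irr}_j$ with $j\ne i$. We prove the kernel inequality
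$$\eta\,U\big(F\,1_{\mathrm{Cr}_i\setminus\mathrm{Irr}_i}\big)\le U\big(F\,1_{\mathrm{Cr}_i^c}\big).\tag{7}$$

**The region to be cut.** Take a history in $\mathrm{Cr}_i\setminus\mathrm{Irr}_i$. Let $\mathcal F$ be the smallest family of clusters that contains

- every cluster containing a path that realizes $\mathrm{Cr}_i$, and
- every cluster with a vertex at step $0$ within distance $2$ of the shadow of a member of $\mathcal F$.

Let $\Gamma$ be the set of cells within distance $1$ of the shadows of $\mathcal F$.

A path realizing $\mathrm{Cr}_i$ starts in a cell whose $k$-site is bad. Otherwise its crossing of the lower slab would give $\mathrm{Hor}_k$ or $\mathrm{Ver}_k$ at a good site. Every vertex of $\mathcal F$ is reached by a walk from such a starting point; this is why jumps were allowed. By $(*)$, we get $\Gamma\subset Z_i$. Since $\mathrm{Ch}_i$ fails, every cluster of $\mathcal F$ is neutral.

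By construction, every vertex at step $0$ over a cell in or adjacent to $\Gamma$ belongs to $\mathcal F$. Its cell therefore lies in $\Gamma^\circ$. Each shadow, together with its $1$-neighbourhood, lies in a single room of $\Gamma$.

By neutrality, the two replicas thus have equal particle numbers in each room at time $0$. They have the same numbers at time $1$, because each block at step $0$ that meets $\Gamma$ lies in a single room.

**The surgery.** Keep all particle positions. In both replicas, replace $O_0\cap\Gamma$ by the union of those rooms of $\Gamma$ that contain particles, and mark all its components. These components are now cut blocks.

The graph changes only over $\Gamma$ at step $0$, so $F$ is unchanged. The edges of the third kind are unchanged too. Hence each cluster outside $\mathcal F$ remains a cluster.

A crossing path in the new graph must use an edge from $(x,0^-)$ to $(x,0^+)$, and necessarily $x\notin\Gamma$. So the path lies in an old cluster outside $\mathcal F$, and cannot realize $\mathrm{Cr}_i$. The new history therefore belongs to $\mathrm{Cr}_i^c$.

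**The cost.** Let $n\le L^{3d+2}$ be the number of particles of either replica in $\Gamma$. Fix the new history and $\Gamma$. The preimages differ only in the occupied sets and marks in $\Gamma$ at step $0$. The corresponding factors of their weights sum to at most $(n!)^2$, by comparison with the free kernel. There are at most $2^{|Z_i|}$ choices of $\Gamma$.

We now bound $b_D(s)$ from below for a new component $D$. Take any admissible endpoints, and match them within each room. Route each particle from its start to the centre of its cell, then through the centres of all cells of its room by moves across faces, and then to its endpoint. The route has length at most $C\ell|\Gamma|$.

A path staying within $\ell/4$ of this route, traversed at constant speed, visits exactly the cells of that room. By the Cameron–Martin formula and Jensen's inequality, such bridges have mass at least $\exp(-C\ell|\Gamma|^2)$. Every room of $D$ contains a particle, so the occupied set is exactly $D$. Using (G2) and the boundedness of $w$, we obtain
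$$\prod_Db_D(s)\ge\exp\big(-Cn\ell(|\Gamma|^2+L+n)\big)\ge\exp(-CL^{7d+5}).$$
Hence $2^{|Z_i|}(n!)^2\prod_Db_D(s)^{-2}\le\eta^{-1}$. This proves (7).

### Step 4. Vertical crossings

Inequality (7) gives
$$(1+\eta)\,U(F1_{\mathrm{Cr}_i})\le U\big(F\,(1+\eta1_{\mathrm{Irr}_i})\big).$$
Apply this successively to each $i\in J$, and then expand the product:
$$(1+\eta)^{|J|}\Big\|\bigcap_{i\in J}\mathrm{Cr}_i\Big\|\le\Big\|\prod_{i\in J}(1+\eta1_{\mathrm{Irr}_i})\Big\|\le(1+\eta/2)^{|J|}.$$
So $(\mathrm{Cr}_i)$ is $e^{-\eta/4}$-rare.

The event $\mathrm{Ver}_{k+1}(z_i)$ implies $\mathrm{Cr}_i$ in each of $M'/(2M)$ disjoint windows. Since $\log_2M'=L^{10d+10}$,
$$\Big\|\bigcap_{i\in J}\mathrm{Ver}_{k+1}(z_i)\Big\|\le\exp\Big(-\frac{\eta M'}{8M}|J|\Big)\le\varepsilon_{k+1}^{|J|}.$$
This completes the proof of Proposition 7. ∎

## 6. Proofs of the theorems

Fix $\ell\ge\ell_0$ and a nonresonant $\mu\in[0,1/\ell]$. Constants may now depend on $\ell$. It suffices to prove the bounds with cells in place of unit cubes in the definition of $\gamma_{xy}$. We prove the conclusions of Theorem 2 at $\mu$, and those of Theorem 1 at every positive $\rho\in\partial p(\mu)$. Section 6.5 then identifies these parameters.

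### 6.1 Moving particles

Put $\delta_k=3\varepsilon_k^{1/3}$ and $m=\delta_k^{-1/2}$. Let $f,g$ be unit vectors supported in distinct cells $x,y$. Define the contraction
$$A=m^{-1}a^*(f)a(g)\,1(N_x+N_y\le m).$$
In any state,
$$\big|\langle a^*(f)a(g)\rangle-m\langle A\rangle\big|\le m^{-1}\big\langle(N_x+N_y)^2\big\rangle.\tag{8}$$

**Lemma 8.** Let $|r|>L_k$. Let $x_i$, $i\in J$, be cells at mutual distances greater than $40|r|$, with $[x_i]_k$ good and $B([x_i]_k,10L_k)\subset\Lambda$. Let $A_i$ be an operator as above, or its adjoint, for the cells $x_i$ and $x_i+r$. Then
$$\Big\|T^{M_k}\Big(\prod_{i\in J}A_i\Big)T^{M_k}\Big\|\le\delta_k^{|J|}.$$

*Proof.* Replacing $f,g$ by $|f|,|g|$ can only increase the norm, so assume they are nonnegative. Take two replicas in $\Lambda$, with the insertion $(\prod_iA_i)\otimes1$. The norm to be bounded is then $\|1\|$. By (3) and Proposition 7, it suffices to show that for each $i$, either $\mathrm{Hor}_k([x_i]_k)$ occurs or $\mathrm{Ver}_k([x_i]_k)$ occurs in one of the two slabs.

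Suppose not. Let $\Gamma$ be the smallest set of cells with two properties: it contains $x_i$, and it contains the shadow of every cluster, of either slab, that has a central vertex over $\Gamma$.

All vertices of these clusters are reached by walks starting over $x_i$. So $\Gamma\subset B(x_i,L_k)$. None of these clusters crosses its slab, so all are neutral. The two replicas therefore have equal particle numbers in $\Gamma$, both just before and just after the insertion. But the insertion changes this number by one in replica 1 and not at all in replica 2. This is a contradiction. ∎

### 6.2 The conclusions of Theorem 2

Let $\Psi\ge0$ be the ground state. Then $K\Psi=0$, so Lemma 2 gives $\langle N_S^4\rangle\le C|S|^4$ for every set $S$ of cells.

**(a)** Let $r$ be the minimum in the statement, measured in cells. We may assume it is large. Take the largest $k$ with $20L_k\le r$, so that $L_k\ge cr^{1/\alpha}$.

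If $[x]_k$ is good, Lemma 8 and (8) give $\gamma_{xy}\le C\delta_k^{1/2}$. In all cases $\gamma_{xy}\le C$. Hence $\mathbb E\gamma_{xy}\le C(\delta_k^{1/2}+\pi_k)$, and Lemma 6(b) finishes the proof.

**(b)** We may assume that $\|\nabla\varphi\|_\infty=1$ and that $R$ is large. Let $k_*$ be the largest index with $20\ell L_{k_*}\le R$.

Take two replicas in an ordinary window of $2M_{k_*}$ steps, and multiply the weights by $\Psi\otimes\Psi$ at both ends. This gives a probability measure. The probability of an event in any subwindow is at most its norm. At time $0$ the replicas are independent, each with law $\Psi^2$.

Thus $2\operatorname{Var}N(\varphi)$ is the second moment of the difference $Q$ between their values of $N(\varphi)$ at time $0$. Write $Q=\sum_{\mathcal C}Q_{\mathcal C}$ according to the clusters meeting layer $0^-$.

Call a cluster *small* if it avoids the first and last steps and has diameter at most $2L_{k_*}$. For a cell $x$ meeting $\operatorname{supp}\varphi$, let $D_x$ be the diameter of the cluster of $(x,0^-)$. Put $D_x=0$ if there is no such vertex, and $D_x=\infty$ if the cluster is not small.

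For $k\le k_*$, the event $D_x>2L_k$ implies $\mathrm{Hor}_k([x]_k)$ in the central window of $2M_k$ steps, or $\mathrm{Ver}_k([x]_k)$ in one of its halves. Its probability, averaged over the disorder, is therefore at most $\pi_k+3\varepsilon_k$.

Exchanging the replicas on one small cluster preserves the measure and the graph, and changes the sign of its $Q_{\mathcal C}$ only. So these terms are orthogonal, given the graph.

A small cluster is neutral, so we may subtract a constant from $\varphi$ in $Q_{\mathcal C}$. If it contains $(x,0^-)$, then $|Q_{\mathcal C}|$ is at most $C(D_x+1)$ times the total number of particles in $B(x,D_x)$. By Cauchy–Schwarz, the sum over small clusters has averaged second moment at most
$$CR^d\Big(1+\sum_kL_{k+1}^{2d+2}(\pi_k+3\varepsilon_k)^{1/2}\Big)\le CR^d.$$
The sum over the other clusters has averaged second moment at most
$$CR^{2d+2}\big(R^d(\pi_{k_*}+3\varepsilon_{k_*})\big)^{1/2}\le C.\qquad∎$$

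### 6.3 Equivalence of ensembles

**Lemma 9.** Let $\Lambda=(-R,R)^d$. Almost surely, $-G_\Lambda/|\Lambda|$ converges on $(-\infty,2)$ to a deterministic convex function $p$. It satisfies $p(s)=0$ for $s\le0$, $p(s)>0$ for $s>0$, and $p(s)=o(s)$ as $s\downarrow0$. If $\mu\in[0,1]$, $\rho\in\partial p(\mu)$ and $n/|\Lambda|\to\rho$, then almost surely
$$E_\Lambda(n)-\mu n-G_\Lambda(\mu)=o(|\Lambda|).$$

*Proof.* For a lattice box $Q$, let $Q^-$ be $Q$ shrunk by the range of $w$. The process $G_{Q^-}(s)$ is stationary, subadditive in $Q$, and lies in $[-C|Q|,0]$. The subadditive ergodic theorem [20] says that such a process, divided by the volume, converges almost surely along centred cubes. By ergodicity the limit is $\inf_Q\mathbb EG_{Q^-}(s)/|Q|=:-p(s)$. Monotonicity in the domain and concavity in $s$ give the first assertion.

For $s>0$, a large box has a one-particle eigenvalue below $s$ with positive probability. Hence $p(s)>0$.

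In a Neumann cube of side $b$ with $V=0$, two particles have energy $e_b>0$. By superadditivity, $n\ge2$ particles have energy at least $ne_b/3$. Neumann bracketing gives $p(s)\le sb^{-d}$ for $0<s\le e_b/3$. Hence $p(s)=o(s)$.

For the last assertion, fix a small $\delta>0$ and a large cube $Q$. Put $\rho_\pm=\mathbb En_{Q^-}(\mu\pm\delta)/|Q|$. These are subgradients at $\mu\pm\delta$ of convex functions converging to $p$. So for large $Q$, some convex combination of $\rho_-$ and $\rho_+$ is within $\delta$ of $\rho$.

Fill $\Lambda$ with translates of $Q$. In the corresponding boxes $Q^-$, use the ground states at $\mu-\delta$ and $\mu+\delta$ in these proportions. By the law of large numbers, for large $R$ this gives a particle number $n'$ with
$$|n'-n|\le2\delta|\Lambda|,\qquad E_\Lambda(n')-\mu n'\le G_\Lambda(\mu)+C\delta|\Lambda|.$$

Finally, $0\le E_\Lambda(j+1)-E_\Lambda(j)\le C$ for $j=O(|\Lambda|)$ and large $R$. For the upper bound, add a particle in the lowest mode of $-\Delta_\Lambda$. This trial state is allowed because the bosonic and unrestricted ground-state energies coincide. Let $\delta\to0$. ∎

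### 6.4 The conclusions of Theorem 1

By Lemma 9, the given states satisfy $\langle K\rangle=o(|\Lambda|)$. By (1), for large $R$,
$$\sum_x\langle N_x^2\rangle\le C|\Lambda|.\tag{9}$$

**(a)** Since $2\gamma_{xy}\le\langle N_x+N_y\rangle$, we may assume that $|r|$ is large. Take the largest $k$ with $L_k<|r|$. Call a cell $x$ *usable* if $[x]_k$ is good and $B(x,41|r|)\subset\Lambda$. By the law of large numbers, (9) and Cauchy–Schwarz, the other cells contribute at most $(C\pi_k^{1/2}+o(1))|\Lambda|$ to $\sum_x\gamma_{x,x+r}$.

Let $x_i$, $i\in J$, be the usable cells in one residue class modulo $41|r|$. Choose $f_i,g_i$ with $\langle a^*(f_i)a(g_i)\rangle=\gamma_{x_i,x_i+r}$, and put $S_i=A_i+A_i^*$. These operators commute and have norm at most $2$.

The operator $W=\prod_i(1+\delta_kS_i)$ is positive definite and invertible. Expanding it and applying Lemma 8 gives
$$\|T^{M_k}WT^{M_k}\|\le e^{2\delta_k^2|J|},\qquad\text{hence}\qquad T^{2M_k}\le e^{2\delta_k^2|J|}\,W^{-1}.$$
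The logarithm is operator monotone, so
$$\log W\le2\delta_k^2|J|+2\ell M_kK.$$
Using $\log(1+u)\ge u-u^2$ for $|u|\le\frac12$, we obtain
$$\sum_{i\in J}\langle S_i\rangle\le6\delta_k|J|+2\ell M_k\delta_k^{-1}\langle K\rangle=6\delta_k|J|+o(|\Lambda|).$$
Sum over the finitely many residue classes, and use (8) and (9):
$$\limsup|\Lambda|^{-1}\sum_x\gamma_{x,x+r}\le C\big(\delta_k^{1/2}+\pi_k^{1/2}\big)\le Ce^{-|r|^\zeta}.$$

**(b)** Fix large $b$ and $\lambda$, and put $s_x=\sum_{|y-x|\le b}\gamma_{xy}$. By (a), $\limsup|\Lambda|^{-1}\sum_xs_x\le C$, independently of $b$. So for large $R$ at most $C|\Lambda|/\lambda$ cells have $s_x>\lambda$. By (9), their mean total particle number is at most $C|\Lambda|\lambda^{-1/2}$.

Make these cells one part of a partition. Group the remaining cells according to a grid of cubes of side $b$. By the Schur test, each such group $P$ has $\|1_P\gamma1_P\|\le\lambda$. Since $\gamma=\sum_P\gamma^{1/2}1_P\gamma^{1/2}$,
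$$\|\gamma\|\le\sum_P\|1_P\gamma1_P\|\le C|\Lambda|\big(\lambda^{-1/2}+\lambda b^{-d}\big).$$
Let $R\to\infty$, then $b\to\infty$, and then $\lambda\to\infty$.

**(c)** Put $t=1/\delta$, so that $1(-\Delta_\Lambda\le\delta)\le e\cdot e^{t\Delta_\Lambda}$. The Gaussian bound on the heat kernel gives, in trace and Hilbert–Schmidt norms,
$$\|1_xe^{t\Delta_\Lambda}1_y\|_1\le\sum_z\|1_xe^{t\Delta_\Lambda/2}1_z\|_2\,\|1_ze^{t\Delta_\Lambda/2}1_y\|_2\le Ct^{-d/2}e^{-c|x-y|^2/t}.$$
Therefore
$$\operatorname{tr}\big(\gamma e^{t\Delta_\Lambda}\big)\le Ct^{-d/2}\sum_re^{-c|r|^2/t}\sum_x\gamma_{x,x+r}.$$
The inner sum is at most $n$. Dominated convergence and (a) give the claim. ∎

### 6.5 The range of parameters

Under (A3), take $\ell=\ell_0$ and $\mu_0=1/\ell_0$. By Lemma 6(a), every $\mu\in[0,\mu_0]$ is nonresonant. This proves Theorem 2.

Put $\rho_0=p(\mu_0)/\mu_0>0$. For $0<\rho<\rho_0$, the concave function $s\rho-p(s)$ attains its maximum at some $\mu\in[0,\mu_0)$. Then $\rho\in\partial p(\mu)$. This proves Theorem 1.

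Without (A3), let $\mathcal M$ be the set of $\mu>0$ that lie in $[0,1/\ell]$ and are nonresonant for some $\ell\ge\ell_0$. Lemma 6(a) with $\ell=\lfloor1/s\rfloor$ gives the measure bound. For small $\mu$, every $\rho\in\partial p(\mu)$ lies between $p(\mu)/\mu$ and $p(2\mu)/\mu$. By Lemma 9, these densities are positive and tend to $0$ with $\mu$. This proves Theorem 3. ∎

## References

1. M. Kac, J. M. Luttinger, *Bose–Einstein condensation in the presence of impurities*, I and II, J. Math. Phys. 14 (1973) and 15 (1974).
2. O. Lenoble, L. A. Pastur, V. A. Zagrebnov, *Bose–Einstein condensation in random potentials*, C. R. Physique 5 (2004).
3. J. Kerner, M. Pechmann, W. Spitzer, *On a condition for type-I Bose–Einstein condensation in random potentials in d dimensions*, J. Math. Pures Appl. 143 (2020).
4. A.-S. Sznitman, *On the spectral gap in the Kac–Luttinger model and Bose–Einstein condensation*, arXiv:2203.08123.
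5. T. Jaeck, J. V. Pulé, V. A. Zagrebnov, *On the nature of Bose–Einstein condensation in disordered systems*, J. Stat. Phys. 137 (2009).
6. T. Giamarchi, H. J. Schulz, *Anderson localization and interactions in one-dimensional metals*, Phys. Rev. B 37 (1988).
7. M. P. A. Fisher, P. B. Weichman, G. Grinstein, D. S. Fisher, *Boson localization and the superfluid–insulator transition*, Phys. Rev. B 40 (1989).
8. G. M. Falco, T. Nattermann, V. L. Pokrovsky, *Weakly interacting Bose gas in a random environment*, Phys. Rev. B 80 (2009).
9. R. Seiringer, J. Yngvason, V. A. Zagrebnov, arXiv:1209.4046; M. Könenberg, T. Moser, R. Seiringer, J. Yngvason, arXiv:1407.3568.
10. C. Boccato, J. Kerner, M. Pechmann, *Interacting many-particle systems in the random Kac–Luttinger model and proof of Bose–Einstein condensation*, J. Math. Pures Appl. (2024).
11. C. Boccato, J. Kerner, M. Pechmann, W. Spitzer, *Existence and absence of Bose–Einstein condensation in the interacting random Kac–Luttinger model*, arXiv:2606.30277.
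12. R. Seiringer, S. Warzel, *Decay of correlations and absence of superfluidity in the disordered Tonks–Girardeau gas*, arXiv:1512.05282.
13. OpenAI, *Ground-state condensation in the dilute hard-sphere gas* and *Quantum depletion for fixed bounded repulsive potentials*, preprints (2026), github.com/openai/math.
14. R. Resta, S. Sorella, *Electron localization in the insulating state*, Phys. Rev. Lett. 82 (1999).
15. J. Fröhlich, T. Spencer, *Absence of diffusion in the Anderson tight binding model for large disorder or low energy*, Commun. Math. Phys. 88 (1983).
16. A. Klein, *Extinction of contact and percolation processes in a random environment*, Ann. Probab. 22 (1994); A. Klein, J. F. Perez, *Localization in the ground state of a disordered array of quantum rotators*, Commun. Math. Phys. 147 (1992).
17. J. van den Berg, *A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet*, Commun. Math. Phys. 152 (1993); S. Sheffield, *Random surfaces*, Astérisque 304 (2005).
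18. E. Nummelin, *A splitting technique for Harris recurrent Markov chains*, Z. Wahrsch. Verw. Gebiete 43 (1978).
19. F. Wegner, *Bounds on the density of states in disordered systems*, Z. Phys. B 44 (1981).
20. M. A. Akcoglu, U. Krengel, *Ergodic theorems for superadditive processes*, J. Reine Angew. Math. 323 (1981).
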